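\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\intr}{int}

\begin{document}

\title[Polynomial integrability and the interior problem]
{Polynomial integrability and the interior problem of tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 44A12, 52A20; Secondary 32E20}
\keywords{Convex bodies, Radon transform, interior problem, polynomial hulls}

\begin{abstract}
Let $K\subset L$ be planar convex bodies. We prove that distributions supported in $L$ are determined by their integrals over the lines meeting the interior of $K$ if and only if no ellipse lies between $K$ and $L$. This settles the uniqueness question in the interior problem of tomography for convex regions and disproves a conjecture of Boman. The same criterion holds for origin-symmetric bodies in $\R^3$. In every dimension, we extend the characterizations of ellipsoids by polynomial integrability from one body to a pair of bodies.
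\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a compactly supported function or distribution on $\R^n$, $n\ge2$. Its {\it parallel section function}, or Radon transform, is
$$A_{f,\xi}(t)=\int_{\xi^\perp+t\xi}f,\qquad \xi\in S^{n-1},\ t\in\R.$$
A convex body $K$ is polynomially integrable in the sense of Agranovsky \cite{A} if, for $f=\chi_K$, these functions are polynomials of bounded degree on their supports. The notion comes from Arnold's problem on algebraically integrable bodies, which was solved by Vassiliev \cite{V} in even dimensions and recently by Shan \cite{Sh} for smooth convex bodies in odd dimensions.

By \cite{A} and the theorem of Koldobsky, Merkurjev and Yaskin \cite{KMY}, a smooth polynomially integrable body is an ellipsoid of odd dimension. Yaskin \cite{Y} removed the smoothness assumption and passed from volume to dual quermassintegrals. Boman \cite{B1,B2} showed that $K$ must be an ellipsoid even when $\chi_K$ is replaced by an arbitrary nonzero distribution supported in $K$. See \cite{ABKVY} for a survey.

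In these theorems one body plays two roles: it carries $f$, and it selects the hyperplanes. In tomography the roles are played by different bodies. Let $K\subset L$ be convex bodies. We call the pair $(K,L)$ {\it polynomially integrable} if there are an integer $N$ and a nonzero distribution $f$ supported in $L$ such that every $A_{f,\xi}$ is a polynomial of degree at most $N$ on the interval where $\xi^\perp+t\xi$ meets $\intr K$. If all these polynomials are zero, we call $f$ a {\it ghost} of the pair. Differentiating $f$, one sees that every polynomially integrable pair has a ghost.

The {\it interior problem} is to recover an object supported in $L$ from its integrals over the hyperplanes that meet a region of interest $K$. Its solution is unique exactly when there is no ghost. For concentric discs ghosts exist \cite[Section VI.4]{N}, and uniqueness is usually restored by additional information, such as the values of $f$ on a part of $K$ \cite{CNDK}. Boman \cite{B1} conjectured that uniqueness always fails in the plane: for every closed subset $K$ of a bounded open convex set $D$, there should be a smooth function supported in $D$, not identically zero on $K$, whose integrals over all lines meeting $K$ vanish. His theorem treats the limiting case $K=L$. Its proof uses the fact that $A_{f,\xi}$ is then supported at two points, and does not apply when there is room between the bodies.

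Our main result, Theorem \ref{plane}, is the following.
\begin{quote}
{\it A pair of planar convex bodies $K\subset L$ has a ghost if and only if there is an ellipse $E$ with $K\subset E\subset L$.}
\end{quote}
No smoothness or symmetry is assumed. Thus the conjecture fails for every convex body $K$ other than an ellipse, as soon as $D$ is close enough to $K$. For example, if $K$ is a triangle centered at the origin, uniqueness holds for $(K,\rho K)$ precisely when $\rho<2$. For a square the threshold is $\sqrt2$.

Theorem \ref{space} gives the same criterion for origin-symmetric bodies in $\R^3$. Theorem \ref{all} shows that, in every dimension, ellipsoids are the only convex bodies having ghosts in all their neighborhoods. Theorem \ref{dual} is a two-body version of Yaskin's theorem on dual quermassintegrals.

The proofs view the Radon transform of a ghost as a measure on a compact subset of $\C^2$. The classical moment conditions of Helgason and Ludwig force this set to have a nontrivial polynomial hull. If no ellipse fits, an alternation argument in the manner of Chebyshev produces a rational function that rules out such a hull. The model for this last step is the work of Alexander and Wermer \cite{AW} and S{\l}odkowski \cite{Sl} on sets with convex fibers over the circle. We do not use their theorem, and in our main case the fibers are disconnected.

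\section{Definitions and auxiliary facts}

A convex body is a compact convex set with nonempty interior. We write $h_K$ for its support function and $K^\circ$ for its polar. Ellipses and ellipsoids are solid and have arbitrary centers. We say that $E$ lies {\it between} $K$ and $L$ if $K\subset E\subset L$. By Blaschke's selection theorem, the existence of an ellipsoid between two convex bodies is preserved under limits. If the origin is in $\intr K$, it is also preserved by passing to $(L^\circ,K^\circ)$. A convex body is an ellipsoid if all its two-dimensional projections are ellipses, or if all its two-dimensional sections through a fixed interior point are ellipses; see \cite[Sections 3.1 and 7.1]{Ga}.

For a distribution $f$, we define $A_{f,\xi}$ as the image of $f$ under $x\mapsto\ip x\xi$. Its Fourier transform is $s\mapsto\hat f(s\xi)$. Hence the family $A_{f,\xi}$ determines $f$, and
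$$A_{\partial_1f,\xi}=\xi_1A_{f,\xi}',\qquad A_{f*g,\xi}=A_{f,\xi}*A_{g,\xi}.$$
Suppose that the origin is in $\intr K$ and $0<\delta<1$. Mollifying a ghost of $(K,L)$ gives a smooth ghost of $((1-\delta)K,(1+\delta)L)$. So, when deducing the existence of an ellipsoid between $K$ and $L$, we may assume that the ghost is smooth.

We use coordinates $(\lambda,w)$ on $\C^2$. The {\it polynomial hull} $\widehat X$ of a compact set $X\subset\C^2$ consists of the points at which $|p|\le\max_X|p|$ for every polynomial $p$. The Oka--Weil theorem \cite{St} states that a function holomorphic near $\widehat X$ is a uniform limit of polynomials on $\widehat X$. Applying it to $e^{-iF}$, we get
\begin{equation}\label{max}
\max_{\widehat X}\im F=\max_X\im F\qquad\text{for $F$ holomorphic near $\widehat X$.}
\end{equation}
Our sets $X$ will lie in $\{|\lambda|=1\}$, so that $|\lambda|\le1$ on $\widehat X$.

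\begin{lemma}\label{ann}
Let $\mu$ be a complex measure on $X$ with $\int\lambda^jw^k\,d\mu=0$ for all $j\ge1$ and $k\ge0$. If $\lambda\ne0$ on $\widehat X$, then these integrals vanish for all $j\in\mathbb Z$ and $k\ge 0$.
\end{lemma}

\begin{proof}
Approximate $\lambda^{j-1}w^k$ by polynomials and multiply by $\lambda$.
\end{proof}

The next lemma extends \eqref{max} to functions with poles on $X$.

\begin{lemma}\label{sign}
Let $G,\Pi,W$ be polynomials on $\C^2$. Suppose that $G\overline\Pi$ is real on $X$, and that $\re(G\overline W)>0$ at the zeros of $\Pi$ in $X$. Suppose also that for small $\epsilon>0$ there are polynomials $\Pi_\epsilon$ without zeros on $\widehat X$ such that $\Pi_\epsilon=\Pi+i\epsilon W+O(\epsilon^2)$ uniformly on $\widehat X$. Then $\im(G/\Pi)\le0$ at all points of $\widehat X$ where $\Pi\ne0$.
\end{lemma}

\begin{proof}
On $X$ we have
$$\im\frac G{\Pi_\epsilon}=\frac{-\epsilon\re(G\overline W)+O(\epsilon^2)}{|\Pi_\epsilon|^2}.$$
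For small $\epsilon$ this is negative on a fixed neighborhood of the zeros of $\Pi$ in $X$, and it is $O(\epsilon)$ on the rest of $X$. Apply \eqref{max} and let $\epsilon\to0$.
\end{proof}

Put
$$\zeta=\zeta(\lambda)=\Big(\frac{\lambda+1}2,\ \frac{\lambda-1}{2i}\Big).$$
Then $\zeta(e^{2i\theta})=e^{i\theta}(\cos\theta,\sin\theta)$ and $\im(\overline{\zeta_1}\zeta_2)=(1-|\lambda|^2)/4$. We extend the inner product and the determinant bilinearly to $\C^2$. For $u\in\R^2\setminus\{0\}$ and $\epsilon>0$ it follows that
\begin{equation}\label{half}
\im\frac{\det(u,\zeta)}{\ip u\zeta}>0\ \text{ if }|\lambda|<1,\qquad
\det(u,\zeta)+i\epsilon\ip u\zeta\ne0\ \text{ if }|\lambda|\le1.
\end{equation}

Finally, we need the Funk--Hecke formula \cite{Gr}. If $H_l$ is a spherical harmonic of degree $l$, then
$$\int_{S^{n-1}}\Phi(\ip\theta\xi)H_l(\xi)\,d\xi
=|S^{n-2}|\,H_l(\theta)\int_{-1}^1\Phi(z)P_l^n(z)(1-z^2)^{\frac{n-3}2}dz,$$
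whenever $\Phi(z)(1-z^2)^{(n-3)/2}$ is integrable. The Legendre polynomial $P_l^n$ has degree $l$, the parity of $l$, and simple real zeros.

\section{Main results}

\begin{lemma}\label{ell}
A pair $K\subset L$ in $\R^n$ is polynomially integrable if and only if it has a ghost. This is the case if an ellipsoid lies between $K$ and $L$.
\end{lemma}

\begin{proof}
If $f$ and $N$ are as in the definition of a polynomially integrable pair, then $\partial_1^{N+1}f$ is a ghost. It is nonzero because $f$ is nonzero and has compact support. The converse is trivial.

The existence of a ghost is affine invariant, so let the ellipsoid be the unit ball. Take $f=(1-|x|^2)^a$ on the ball and $f=0$ outside, where $a=0$ for odd $n$ and $a=1/2$ for even $n$. Then $A_{f,\xi}(t)=c(1-t^2)^{a+(n-1)/2}$ is a polynomial on $(-1,1)$.
\end{proof}

For the converse in the plane we first describe the obstruction to fitting an ellipse.

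\begin{lemma}\label{alt}
Let $U\subset V$ be planar convex bodies with no ellipse between them. Then some ellipse has six boundary points $p_0,\dots,p_5$, in counterclockwise order, with $p_j\in\intr U$ for even $j$ and $p_j\notin V$ for odd $j$.
\end{lemma}

\begin{proof}
Place the origin in $\intr U$. Let $s>1$ be the least number for which an ellipse $E$ lies between $U$ and $sV$. Write $E=\{Q\le0\}$, with $Q$ a quadratic polynomial. The closed sets $C_0=\partial E\cap U$ and $C_1=\partial E\cap\partial(sV)$ are disjoint.

No polynomial $P$ of degree at most two is negative on $C_0$ and positive on $C_1$. Otherwise, for small $\delta>0$, the polynomial $Q+\delta P$ would be negative on $U$ and positive outside $\intr(sV)$, and $s$ could be decreased. In particular, both sets are nonempty.

Cut $\partial E$ at finitely many points outside $C_0\cup C_1$ into arcs, each meeting exactly one of the two sets, with $C_0$ and $C_1$ alternating. If there were two or four arcs, a product of one or two affine functions vanishing at the cut points would be a forbidden $P$. So there are six points lying alternately in $C_0$ and $C_1$. It remains to shrink $E$ slightly towards the origin.
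\end{proof}

\begin{proposition}\label{ring}
Let $U\subset V$ be planar convex bodies, with the origin in $\intr U$ and no ellipse between them. Let $\mu$ be a complex measure on $\Omega=V\setminus\intr U$, and let $k_0\ge0$ be an integer. Suppose that, in polar coordinates,
\begin{equation}\label{mom}
\int r^{-k}e^{i(k+2j)\theta}\,d\mu=0\qquad\text{for all integers }k\ge k_0,\ j\ge1.
\end{equation}
Then $\mu=0$.
\end{proposition}

\begin{proof}
Identify $\Omega$ with a compact set $X\subset\C^2$ by the map
$$\eta=r(\cos\theta,\sin\theta)\ \longmapsto\ (\lambda,w)=(e^{2i\theta},\,e^{i\theta}/r).$$
On $X$ we have $\zeta=w\eta$. We will prove that $\widehat X=X$. By \eqref{mom} and Lemma \ref{ann}, the measure $w^{k_0}\mu$ then annihilates $\lambda^jw^k$ for all $j\in\mathbb Z$ and $k\ge0$. Since $\overline\lambda=1/\lambda$ and $\overline w=w/\lambda$ on $X$, the Stone--Weierstrass theorem gives $\mu=0$.

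Let $|\lambda_0|=1$ and $(\lambda_0,w_0)\notin X$. The fiber of $X$ over $\lambda_0$ lies on a real line in $\C$. By Runge's theorem, there is a polynomial $p$ with $p(w_0)=1$ and $|p|<1/2$ on this fiber. For large $k$, the polynomial $p(w)\big((1+\overline{\lambda_0}\lambda)/2\big)^k$ shows that $(\lambda_0,w_0)\notin\widehat X$. Therefore
$$\widehat X=X\cup Y,\qquad Y=\widehat X\cap\{|\lambda|<1\},$$
and we must show that $Y$ is empty.

\smallskip
{\it Step 1: the position of $Y$.}
To a real affine function $\ell(\eta)=\ip a{\eta-c}$ associate the polynomial $\ell^*=\ip a{\zeta-wc}$. It equals $w\ell(\eta)$ on $X$. If $\tilde\ell(\eta)=\ip{\tilde a}{\eta-c}$ vanishes at the same point $c$, then
\begin{equation}\label{J}
\im\big(\overline{\ell^*}\,\tilde\ell^*\big)=\det(a,\tilde a)\,J(c),\qquad
J(c)=\im\big(\overline{(\zeta_1-wc_1)}\,(\zeta_2-wc_2)\big).
\end{equation}
We claim that at each point of $Y$,
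\begin{equation}\label{pos}
J(c)>0\qquad\text{for all }c\in\intr U.
\end{equation}
The function $J$ is affine in $c$ and $J(0)>0$. So it suffices to prove $J(c)\ge0$ for $c\in\intr U\setminus\{0\}$. Take
$$G=\ip c{\zeta-wc},\qquad \Pi=\det(c,\zeta),\qquad W=\ip c\zeta,\qquad \Pi_\epsilon=\Pi+i\epsilon W.$$
By \eqref{half}, $\Pi_\epsilon$ has no zeros on $\widehat X$, and $\Pi$ has none on $Y$. The product $G\overline\Pi$ is real on $X$. A zero of $\Pi$ in $X$ corresponds to $\eta=sc$ with $s\notin[0,1]$, and there $G\overline W=|w|^2|c|^4s(s-1)>0$. Lemma \ref{sign} and \eqref{J} give $|c|^2J(c)=\im(\overline G\,\Pi)\ge0$ on $Y$.

\smallskip
{\it Step 2: three diagonals.}
Take the ellipse $\{Q\le0\}$ and the points $p_j$ of Lemma \ref{alt}, with indices modulo $6$. Put
$$v_j=p_j-p_{j+3},\qquad \ell_j(\eta)=\det(v_j,\eta-p_j),\qquad D_j=\{\ell_j=0\}.$$
Then $\ell_{j+3}=-\ell_j$. Both $\det(v_j,v_{j+1})$ and $\det(v_j,v_{j+2})$ are positive, since each is twice the area of a convex quadrilateral with these diagonals. Each of the three lines $D_j$ passes through a vertex of the triangle $p_0p_2p_4$ and crosses the opposite side. Hence their pairwise intersection points lie in this triangle, and so in $\intr U$.

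Every point $\eta\in\Omega$ on one of these lines has, for a suitable index $j$, the following property: $\eta-c$ is a positive multiple of $v_j$ for all $c\in D_j\cap\intr U$. We claim that
\begin{equation}\label{signs}
\ell_{j+1}(\eta)<0,\qquad \ell_{j+2}(\eta)<0,\qquad (-1)^jQ(\eta)>0.
\end{equation}
For the first two inequalities, take $c=D_j\cap D_{j+1}$ and $c=D_j\cap D_{j+2}$. If $j$ is even, take $c=p_j$ to see that $\eta$ is outside the ellipse. If $j$ is odd, take $c=p_{j+3}$. Since $\eta\in V$ and $p_j\notin V$, the point $\eta$ then lies on the open chord from $p_{j+3}$ to $p_j$. This proves \eqref{signs}.

\smallskip
{\it Step 3: $w$ has no zeros on $\widehat X$.}
By \eqref{J} and \eqref{pos}, the polynomials $\ell_j^*$ have no zeros on $Y$, and
\begin{equation}\label{ratio}
\im(\ell_{j+1}^*/\ell_j^*)>0\qquad\text{on }Y.
\end{equation}
Consequently $\ell_j^*-i\epsilon\ell_{j+1}^*\ne0$ on $Y$ for $\epsilon>0$. The same holds on $X$, because $\ell_j$ and $\ell_{j+1}$ have no common zero in $\Omega$. Define $\Pi=\ell_0^*\ell_1^*\ell_2^*$, and define $W$ by
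$$\Pi_\epsilon=\prod_{j=0}^2(\ell_j^*-i\epsilon\ell_{j+1}^*)=\Pi+i\epsilon W+O(\epsilon^2).$$
Shifting all indices by one changes the sign of $\Pi_\epsilon$. Therefore, at a zero of $\Pi$ in $X$, with $j$ as in \eqref{signs},
$$W=(-1)^{j+1}w^3\,\ell_{j+1}(\eta)^2\,\ell_{j+2}(\eta).$$
By \eqref{signs}, the real number $W/w^3$ is nonzero and has the sign of $Q(\eta)$.

Now let
$$G=w^3Q(\zeta/w)+\delta\,(\ell_1^*)^2\ell_2^*.$$
The first term is a polynomial divisible by $w$, since $Q$ is quadratic. On $X$ both $G/w^3$ and $\Pi/w^3$ are real. If $\delta>0$ is small, then by compactness $G\overline W>0$ at all zeros of $\Pi$ in $X$. Lemma \ref{sign} gives $\im(G/\Pi)\le0$ on $Y$. At a point of $Y$ with $w=0$ we would have $G/\Pi=\delta\,\ell_1^*/\ell_0^*$, contrary to \eqref{ratio}. Thus $w\ne0$ on $Y$, and clearly $w\ne0$ on $X$.

\smallskip
{\it Step 4: conclusion.}
The functions $\zeta_1/w$ and $\zeta_2/w$ are holomorphic near $\widehat X$ and real on $X$. By \eqref{max}, applied with both signs, they are real on $\widehat X$. Hence $1-|\lambda|^2=4\im(\overline{\zeta_1}\zeta_2)=0$ on $\widehat X$, and $Y$ is empty.
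\end{proof}

\begin{theorem}\label{plane}
For convex bodies $K\subset L$ in $\R^2$ the following are equivalent:
\begin{enumerate}
\item[(i)] the pair $(K,L)$ is polynomially integrable;
\item[(ii)] the pair $(K,L)$ has a ghost;
\item[(iii)] an ellipse lies between $K$ and $L$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{ell}, we only need to derive (iii) from (ii). Place the origin in $\intr K$ and assume that the ghost $f$ is smooth. Write $g(\theta,t)=A_{f,\xi}(t)$ for $\xi=(\cos\theta,\sin\theta)$, so that $g(\theta+\pi,-t)=g(\theta,t)$.

Let $\mu$ be the image of the measure $g\,dt\,d\theta$ on $\{t>0\}$ under $(\theta,t)\mapsto\xi/t$. It is nonzero. For $t>0$ the function $g$ vanishes unless $h_K(\xi)\le t\le h_L(\xi)$, so $\mu$ is supported in $K^\circ\setminus\intr L^\circ$. For $k\ge0$ and $j\ge1$,
$$2\int r^{-k}e^{i(k+2j)\theta}\,d\mu=\int_0^{2\pi}e^{i(k+2j)\theta}\int_{\R^2}f(x)\ip x\xi^k\,dx\,d\theta=0,$$
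because the inner integral is a trigonometric polynomial of degree at most $k$. By Proposition \ref{ring}, an ellipse lies between $L^\circ$ and $K^\circ$. Its polar lies between $K$ and $L$.
\end{proof}

In higher dimensions we restrict the directions to rational curves. A binary form is regarded below both as a homogeneous polynomial and as a function of $\theta$, through $(\cos\theta,\sin\theta)$. We write
$$M_k(\xi)=\int f(x)\ip x\xi^{k}dx,\qquad I(\xi)=[h_K(\xi)^2,\,h_L(\xi)^2].$$

\begin{proposition}\label{curve}
Let $f$ be a smooth ghost of a pair of origin-symmetric convex bodies $K\subset L$ in $\R^n$. Let $\varphi$ be an $n$-tuple of real binary forms of degree $d$ with no common zero on the circle, and let $S$ be a real binary form of degree $2d$. Suppose that at some points $0\le\theta_1<\dots<\theta_{2d+2}<\pi$ the numbers $S(\theta_j)$ lie alternately strictly below and strictly above the intervals $I(\varphi(\theta_j))$. Then $M_{2k}\circ\varphi\equiv0$ for all $k\ge0$.
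\end{proposition}

\begin{proof}
Let $X=\{(e^{2i\theta},se^{2id\theta}):\theta\in[0,\pi],\ s\in I(\varphi(\theta))\}$. Let $\mu$ be the image of $f(x)\,dx\,d\theta$ under
$$(x,\theta)\mapsto\big(e^{2i\theta},\ip x{\varphi(\theta)}^2e^{2id\theta}\big).$$
Since $f$ is a ghost, $\mu$ is supported in $X$. We have
$$\int\lambda^jw^k\,d\mu=\int_0^\pi M_{2k}(\varphi(\theta))\,e^{2i(j+dk)\theta}\,d\theta.$$
This vanishes for $j\ge1$, as $M_{2k}\circ\varphi$ is a form of degree $2dk$. By Lemma \ref{ann}, it suffices to show that $\lambda\ne0$ on $\widehat X$.

Put $u_j=(\cos\theta_j,\sin\theta_j)$, and define $\Pi$ and $W$ by
$$\Pi_\epsilon=\pm\prod_{j=1}^{2d+2}\big(\det(u_j,\zeta)+i\epsilon\ip{u_j}\zeta\big)=\Pi+i\epsilon W+O(\epsilon^2).$$
On $X$, after division by $e^{i(2d+2)\theta}$, the polynomials $\Pi$, $W$ and $\lambda(w-S(\zeta))$ become respectively $\pm\prod_j\sin(\theta-\theta_j)$, its derivative, and $s-S(\theta)$. The signs of the derivative at the points $\theta_j$ alternate. So for a suitable choice of $\pm$ and small $\delta>0$, Lemma \ref{sign} applies to $G=\lambda(w-S(\zeta))-\delta W$. But at $\lambda=0$,
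$$\frac G\Pi=-\delta\sum_j\frac{\ip{u_j}\zeta}{\det(u_j,\zeta)}$$
has positive imaginary part by \eqref{half}. Hence $\widehat X$ has no point with $\lambda=0$.
\end{proof}

\begin{theorem}\label{space}
A pair of origin-symmetric convex bodies $K\subset L$ in $\R^3$ has a ghost if and only if an ellipsoid lies between $K$ and $L$.
\end{theorem}

\begin{proof}
One direction is Lemma \ref{ell}. Suppose that there is a smooth ghost $f$ but no ellipsoid. The even and odd parts of $f$ are ghosts unless they vanish, and $\partial_1$ takes an odd ghost to an even one. So we may assume that $f$ is even. Fix $k$ with $M_{2k}\not\equiv0$.

Choose inductively a dense sequence of directions at which $M_{2k}\ne0$ and such that, in the projective plane, no three are collinear and no six lie on a conic. No quadratic form $q$ satisfies $q(\xi)\in I(\xi)$ for all these directions, since $\sqrt q$ would be the support function of an ellipsoid between $K$ and $L$. Each of these conditions defines a closed convex set in the six-dimensional space of quadratic forms, and any six define a compact set. By Helly's theorem, the conditions at some seven directions $\xi_0,\dots,\xi_6$ are already incompatible.

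The vectors $(q(\xi_i))_{i=0}^6$ fill a hyperplane $\{\sum c_is_i=0\}$ in $\R^7$, and all $c_i\ne0$. The box $\prod I(\xi_i)$ misses this hyperplane, so we may assume that $\sum c_is_i>0$ on the box. Project the vertex at which this sum is least orthogonally onto the hyperplane. We obtain a quadratic form $q_0$ with
\begin{equation}\label{q0}
c_i\,(s-q_0(\xi_i))>0\qquad\text{for all }s\in I(\xi_i),\quad i=0,\dots,6.
\end{equation}
Since $\sum c_i\,\xi_i\otimes\xi_i=0$ and any three of the $\xi_i$ are independent, comparison of ranks shows that three of the $c_i$ have one sign and four have the other. Let $c_0$ be among the three.

Choose linear coordinates in which $\xi_0=(0,0,1)$. Solving six linear equations in seven unknowns, we find a nonzero real cubic form
$$x_3\,a(x_1,x_2)-b(x_1,x_2),\qquad \deg a=2,\quad\deg b=3,$$
vanishing at $\xi_1,\dots,\xi_6$. It is singular at $\xi_0$. If it were reducible, it would define the union of a real line and a real conic, with $\xi_0$ either on both or a singular point of the conic. Such a union contains at most six of our points. So $a$ and $b$ are nonzero and coprime, and
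$$\varphi=(x_1a,\ x_2a,\ b)$$
has no zeros on the circle.

After a rotation of the $(x_1,x_2)$-plane and a rescaling of the $\xi_i$, we may assume that $a(0,1)\ne0$ and $\xi_i=(1,\tau_i,y_i)$ for $i\ge1$. This does not change the signs of the $c_i$. The $\tau_i$ are distinct, $a(1,\tau_i)\ne0$, and $\varphi(1,\tau_i)=a(1,\tau_i)\xi_i$. At a zero of $a$, the vector $\varphi$ is a nonzero multiple of $\xi_0$.

The polynomial $p(\tau)=a(1,\tau)\prod_{i=1}^6(\tau-\tau_i)$ has degree eight. For every quadratic form $q$, the residues of $q(\varphi(1,\tau))/p(\tau)$ therefore add up to zero. Also $q\circ\varphi\equiv b^2q(\xi_0)$ modulo $a$. Thus
$$\gamma\,q(\xi_0)+\sum_{i=1}^6\frac{a(1,\tau_i)^2}{p'(\tau_i)}\,q(\xi_i)=0,$$
with $\gamma$ independent of $q$. This relation is proportional to $\sum c_iq(\xi_i)=0$. Replacing $p$ by $-p$ if necessary, we see that $p'(\tau_i)$ has the sign of $c_i$ for $i=1,\dots,6$.

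Two of these six signs agree with that of $c_0$, and four do not. If $a(1,\tau)$ did not change sign, there would be three of each. So $a$ has two simple real zeros, and $p$ has eight. The signs of $p'$ at these eight zeros alternate, so each sign occurs four times. Hence at both zeros of $a$ the sign is that of $c_0$.

By \eqref{q0}, the form $S=q_0\circ\varphi$ satisfies the hypothesis of Proposition \ref{curve} with $d=3$. It follows that $M_{2k}(\xi_1)=0$, contrary to the choice of directions.
\end{proof}

\begin{theorem}\label{all}
Let $K\subset L$ be a polynomially integrable pair in $\R^n$. Then for every two-dimensional subspace $H$, an ellipse lies between the projections $K|H$ and $L|H$. If the bodies are origin-symmetric, the same holds for three-dimensional subspaces and ellipsoids.

In particular, if $K$ is not an ellipsoid, then $(K,K+\epsilon B_2^n)$ has no ghost for all sufficiently small $\epsilon>0$.
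\end{theorem}

\begin{proof}
Let $f$ be a ghost, and let $f_H$ be its image under the orthogonal projection onto $H$. Then $A_{f_H,\xi}=A_{f,\xi}$ for $\xi\in H$. The Fourier transform of $f_H$ is the restriction of the nonzero entire function $\hat f$. So for a dense set of subspaces, $f_H$ is a ghost of $(K|H,L|H)$. Apply Theorem \ref{plane} or Theorem \ref{space} and pass to the limit in $H$.

If $K$ is not an ellipsoid, some planar projection $K|H$ is not an ellipse. For small $\epsilon$ there is then no ellipse between $K|H$ and $(K+\epsilon B_2^n)|H$.
\end{proof}

The case $K=L$ is Boman's theorem. We turn to dual quermassintegrals. For a bounded Borel function $f$ with compact support and $1\le m\le n-1$, put
$$A_{f,m,\xi}(t)=\frac m{n-1}\int_{\xi^\perp}f(t\xi+y)\,|y|^{m-n+1}\,dy.$$
For $f=\chi_K$ this is the $m$th dual section function of \cite{Y}.

\begin{theorem}\label{dual}
Let $K\subset L$ be convex bodies in $\R^n$ with the origin in $\intr K$, and let $m$ be even, $2\le m\le n-1$. Let $f$ be a bounded Borel function equal to $1$ on $K$ and to $0$ outside $L$. Suppose that all $A_{f,m,\xi}$ are polynomials of degree at most $N$ on a fixed neighborhood of $t=0$. Then for every two-dimensional subspace $H$, an ellipse lies between $K\cap H$ and $L\cap H$.
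\end{theorem}

\begin{proof}
Average $f$ against a smooth probability density on the rotations and dilations close to the identity. This preserves the hypotheses, with $K$ and $L$ changed arbitrarily little. So we may assume that $f$ is smooth.

We use the multipliers from \cite{Y}. Let $H_l$ be a spherical harmonic of degree $l\ge1$, and put
$$f_l(r)=\int_{S^{n-1}}f(r\theta)H_l(\theta)\,d\theta,\qquad p_l(z)=P_l^n(z)(1-z^2)^{(m-2)/2}.$$
For a test function $\psi$,
$$\int A_{f,m,\xi}(t)\psi(t)\,dt=\frac m{n-1}\int f(x)\,\psi(\ip x\xi)\big(|x|^2-\ip x\xi^2\big)^{\frac{m-n+1}2}dx.$$
Polar coordinates and the Funk--Hecke formula give, with a constant $c>0$,
$$\int_{S^{n-1}}A_{f,m,\xi}(t)H_l(\xi)\,d\xi=c\int_{|t|}^\infty f_l(r)\,r^{m-1}p_l(t/r)\,dr.$$
Since $f_l$ vanishes near zero, for small $t$ the lower limit may be replaced by $0$.

Up to a constant and a possible factor $z$, the polynomial $p_l$ is a product of factors $z^2-\alpha$ with $\alpha>0$. So its coefficient of $z^{k+m}$ is nonzero whenever $k\ge0$ and $l\in\{k+2,k+4,\dots\}$. For $k>N$, comparison of the coefficients of $t^{k+m}$ shows that $\int_0^\infty f_l(r)r^{-k-1}dr=0$ for these $l$. Integrating by parts, we find that
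$$F_k(\theta)=\int_0^\infty r^{-k}\,\frac{\partial}{\partial r}f(r\theta)\,dr$$
is orthogonal to all harmonics of these degrees. Thus $F_k(\theta)+(-1)^kF_k(-\theta)$ is the restriction of a polynomial of degree at most $k$.

Restrict this identity to the unit circle of $H$. It shows that the measure $\mu=\frac{\partial}{\partial r}f(r\theta)\,dr\,d\theta$ on $H$ satisfies \eqref{mom} with $k_0=N+1$. This measure is supported in $(L\setminus\intr K)\cap H$ and has total mass $-2\pi$. Proposition \ref{ring} completes the proof.
\end{proof}

For $K=L$, all planar sections through the origin are ellipses, and we recover Yaskin's characterization of ellipsoids.

\section{Final remarks}

The use of distributions in Theorems \ref{plane} and \ref{space} matters only in the borderline case. If $K\subset\intr E$ and $E\subset\intr L$ for an ellipsoid $E$, then mollifying the ghost of Lemma \ref{ell} gives a smooth one. In the plane that ghost is nonzero and real analytic inside $E$, so a sufficiently fine mollification does not vanish identically on $K$. Hence, for a convex body $K$ in a bounded open convex set $D\subset\R^2$, the function in Boman's conjecture exists exactly when $D$ contains an ellipse that contains $K$.

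For $n\ge4$, and for nonsymmetric bodies in $\R^3$, we have not determined the exact criterion. Lemma \ref{ell} gives a sufficient condition for the existence of a ghost, and Theorem \ref{all} gives a necessary one. Our method also does not reach the question in \cite{Y} on intrinsic volumes of sections, for which the moment conditions used here are not available.

\smallskip
Question. In which dimensions does the existence of a ghost of $(K,L)$ imply that an ellipsoid lies between $K$ and $L$?

\end{document}
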